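# Genealogy and speed of rank-based travelling waves: the Bolthausen–Sznitman, Beta and Kingman regimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Go-or-Grow system of Demircigil and Tomašević, the $K$ rightmost Brownian particles branch and all others drift at speed $\chi$. We find the limiting genealogy for every $\chi\ge0$. It is the Bolthausen–Sznitman coalescent for $\chi\le1$, the Beta$(2-\chi^2,\chi^2)$-coalescent for $1<\chi<\sqrt2$, and Kingman's coalescent for $\chi\ge\sqrt2$. This establishes, for an interacting front, the trichotomy predicted by Birzu, Hallatschek and Korolev. The same proof shows that the genealogy of the $N$-BBM converges to the Bolthausen–Sznitman coalescent, as conjectured by Brunet, Derrida, Mueller and Munier. We also prove the travelling-wave conjecture of Demircigil and Tomašević, find the leading correction to the speed in every regime, and identify the Lévy limit of the front position for $\chi>1$.

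## 1. Introduction

### 1.1 The models

Fix $K\ge1$ and $\chi\ge0$. In the *Go-or-Grow system* [DT], finitely many particles on $\mathbb R$ are driven by independent Brownian motions with generator $\partial_x^2$. The $K$ rightmost particles, the *leaders*, branch at rate 1. The others, the *followers*, do not branch and have drift $\chi$. Let $N_t$ be the number of particles and $\xi_t$ the position of the $K$-th rightmost one.

We also treat the *$N$-BBM*, with $N=K$. It has $K$ particles, each branching at rate 1, and the leftmost particle is removed at every birth. For this model we call all particles leaders and put $\chi=0$.

### 1.2 What was known

[DT] prove that, on bounded time intervals, the Go-or-Grow system converges to a PDE as $K\to\infty$. The minimal wave speed of this PDE is $\sigma^*=2$ for $\chi\le1$ (pulled) and $\sigma^*=\chi+1/\chi$ for $\chi>1$ (pushed). Their Conjecture 2.7 says that for finite $K$ the system has a speed $\sigma_K$ and a limiting law seen from $\xi_t$, and that $\sigma_K\to\sigma^*$. Their Conjecture 2.8 describes a single ancestral line.

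The physics literature predicts much more. Pulled fronts should be slowed by a term of order $(\log K)^{-2}$ [BD] and have a Bolthausen–Sznitman genealogy on the time scale $\log^3K$ [BDMM]. Pushed fronts should split into two classes [BHK]. Below $\sqrt{9/8}$ times the linear speed they are *semi-pushed*, with Beta genealogies. Above it they are *fully pushed*, with Kingman genealogies. The best rigorous results I know are these.

* **Pulled fronts.** The speed correction is proved in [BG] for branching random walks with selection and in [MMQ] for the noisy KPP equation. Maillard [Ma] found the fluctuations of the $N$-BBM. The Bolthausen–Sznitman coalescent was obtained for branching Brownian motion (BBM) with absorption, which has no interaction [BBS], and for a different mutation–selection model [Sc2]. To my knowledge the genealogy of the $N$-BBM was open.
* **Semi-pushed fronts.** Stable limits are known for a BBM without interaction [To, FST]. Beta-coalescents appear in an exactly solvable discrete-time selection model [CM]. I know of no result for an interacting semi-pushed front. For stochastic reaction–diffusion equations, [EFHP] describe the front position in this range as "fully open".
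* **Fully pushed fronts.** Kingman's coalescent is known for a bistable Moran model [EP], which covers part of this regime. The case without interaction is in [ST]. Brownian front fluctuations for stochastic reaction–diffusion equations are proved in [EFHP].

### 1.3 Results

Put $L=\log K$, $\alpha=\chi^2$ and $a=\min(\max(\alpha,1),2)$. Let $\Lambda$ be the Beta$(2-a,a)$ law if $a<2$, and $\delta_0$ if $a=2$. In the $\Lambda$-coalescent [Pi], any $k$ of $b$ blocks merge at rate
$$\Lambda_{b,k}=\int q^{k-2}(1-q)^{b-k}\Lambda(dq).$$
Define $\varepsilon_K$ by the table below. There $Z_*=\alpha^2/(\alpha-1)$, and $I\in(0,\infty)$ is the integral in (4).

| Regime | Coalescent | $\varepsilon_K$ |
|---|---|---|
| $\chi<1$, and the $N$-BBM | Bolthausen–Sznitman | $2\pi^2/L^3$ |
| $\chi=1$ | Bolthausen–Sznitman | $\pi^2/(2L^3)$ |
| $1<\chi<\sqrt2$ | Beta$(2-\alpha,\alpha)$ | $(\alpha-1)\alpha^2\Gamma(\alpha)IZ_*^{-\alpha}K^{1-\alpha}$ |
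| $\chi=\sqrt2$ | Kingman | $L/(4K)$ |
| $\chi>\sqrt2$ | Kingman | $2\alpha/((\alpha-2)Z_*^2K)$ |

At $\chi=\sqrt2$ we have $\sigma^*/2=\sqrt{9/8}$, the predicted threshold. In Theorems 1 and 3 the initial configurations are deterministic and arbitrary, subject only to $K\le N_0\le2K$.

**Theorem 1 (genealogy).** *Consider the Go-or-Grow system with any $\chi\ge0$, or the $N$-BBM. Fix $T>0$ and sample $n$ leaders uniformly at time $T/\varepsilon_K$. Let $\Pi^K(s)$ be the partition of the sample according to ancestors at time $(T-s)/\varepsilon_K$. As $K\to\infty$, the finite-dimensional distributions of $(\Pi^K(s))_{0\le s<T}$ converge to those of the $\Lambda$-coalescent.*

**Theorem 2 (speed).** *Consider the Go-or-Grow system.*

*(a) For each $K$ there is a constant $\sigma_K$ such that $\xi_t/t\to\sigma_K$ almost surely. The point measure seen from $\xi_t$ converges in law, for the vague topology, as $t\to\infty$. Neither limit depends on the finite initial configuration.*

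*(b) Let $\varpi=\pi$ if $\chi<1$ and $\varpi=\pi/2$ if $\chi=1$. As $K\to\infty$,*
$$\sigma_K=2-\frac{\varpi^2}{L^2}+O\Big(\frac{\log L}{L^3}\Big)\quad(\chi\le1),\qquad \sigma^*-\sigma_K\sim\frac{\chi\,\varepsilon_K}{a(a-1)}\quad(\chi>1).$$

**Theorem 3 (pushed fronts).** *Let $\chi>1$ and let $t=t_K$ satisfy $t_K/L\to\infty$.*

*(a) The point measure at time $t$, seen from $\xi_t$ and divided by $K$, converges vaguely in probability to $u_*(z)\,dz$, where $u_*(z)=\chi\min(1,e^{-\chi z})$.*

*(b) The process $\chi^{-1}(\xi_{t+s/\varepsilon_K}-\xi_t-\sigma^*s/\varepsilon_K)$, $s\ge0$, converges in finite-dimensional distributions to the Lévy process with $\mathbb Ee^{i\theta\mathcal X_s}=e^{s\Psi(\theta)}$, where*
$$\Psi(\theta)=\int\Big((1-q)^{-i\theta}-1-\frac{i\theta q}{1-q}\Big)\frac{\Lambda(dq)}{q^2}.$$
*For $\chi\ge\sqrt2$ this means $\mathcal X_s=B_s-s/2$.*

*(c) Sample a leader uniformly at time $t$. The position of its ancestor at time $t-s$, relative to $\xi_{t-s}$, converges in finite-dimensional distributions to the diffusion*
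$$dY_s=(1/\chi-\chi\mathbf 1_{Y_s>0})\,ds+\sqrt2\,dB_s,\qquad Y_0\sim\mathrm{Exp}(\chi).$$

Theorem 2 proves Conjecture 2.7 of [DT]. The diffusion in Theorem 3(c) is the one in their Conjecture 2.8. I do not treat single ancestral lines or front fluctuations for $\chi\le1$.

### 1.4 Method

We build sampling formulas from KPP travelling waves, using the multiplicative martingales of McKean and Neveu [Ne]. Free branching leaves these functionals exactly invariant. Their generator therefore involves only the followers, or the removed particle. The rare excursions that cause multiple mergers never have to be analysed.

For $\chi>1$ we use the monotone wave of speed $\sigma^*$. This amounts to sampling with heavy-tailed weights, as in [Sc1]. For $\chi\le1$ we use an oscillating wave of speed slightly below 2, with the sine shape of [BD]. We then show that the losses are neutral by switching paths, as in [KM].

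## 2. Notation and a reduction

Let $\mathcal L$ be the generator and $(x_i)$ the configuration. Put $\kappa_i=1$ for followers and $\kappa_i=0$ for leaders. In the $N$-BBM, put $\kappa_i=K$ for the leftmost particle and $\kappa_i=0$ otherwise. In both models,
$$\mathcal L\sum_if(x_i)=\sum_i(f''+f)(x_i)-\sum_i\kappa_i(f-\chi f')(x_i).\tag1$$
We call the last term the *loss*. Outside Section 6, $K$ is large, and constants $c,C$ do not depend on $K$ or on the configuration.

A *family from time $u$* is the set of living descendants of one particle alive at time $u$. For weights $\nu=(\nu_i)$ write $\nu(A)=\sum_{i\in A}\nu_i$.

Fix $0<s_1<\dots<s_m<T$ and partitions $\pi_1,\dots,\pi_m$ of $\{1,\dots,n\}$. Put $u_0=T/\varepsilon_K$ and $u_l=(T-s_l)/\varepsilon_K$. At times $t\ge u_1$, let $H(i_1,\dots,i_n)$ be the indicator that, for every $l$, particles indexed by the same block of $\pi_l$ belong to the same family from time $u_l$.

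For a partition $\pi$ with $b$ blocks, let $H^\pi$ be the function of $b$ particles obtained by identifying the variables in each block. Put
$$H^\pi[\nu]=\sum\nu_{i_1}\cdots\nu_{i_b}H^\pi(i_1,\dots,i_b),\qquad \mathbf H[\nu]=(H^\pi[\nu])_\pi .$$
Let $\mathbf Q$ be the generator matrix of the $\Lambda$-coalescent $\Pi$. In each regime we will find weights $p_i\ge0$, depending only on the configuration and with $\sum p_i\le1$, such that for all these choices:

* **(G1)** At time $u_0$, $\sum p_i\to1$ and $\max p_i\to0$ in probability.
* **(G2)** $\mathbb E\,\mathbf H[p(u_0)]=e^{s_1\mathbf Q}\,\mathbb E\,\mathbf H[p(u_1)]+o(1)$.
* **(G3)** $\mathbb EH[\nu]=\mathbb EH[p(u_0)]+o(1)$, where $\nu$ is uniform on the leaders at time $u_0$.

These imply Theorem 1. By (G1) for $T-s_1$, independent samples from $p(u_1)$ are distinct with high probability. At time $u_1$, the constraint $l=1$ in $H^\pi$ then just says that $\pi$ is coarser than $\pi_1$. By (G2) and induction on $m$,
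$$\mathbb EH^\pi[p(u_0)]\to\mathbb P_\pi\big(\Pi(s_l)\text{ is coarser than }\pi_l\text{ for all }l\big).$$
These probabilities determine the finite-dimensional distributions, and (G3) passes to uniform sampling.

## 3. Pushed fronts

In this section $\chi>1$ and $\lambda=1/\chi$. Put
$$Z=\sum e^{\lambda x_i},\qquad p_i=e^{\lambda x_i}/Z,\qquad p_*=\max p_i,\qquad \mathcal L_*=\mathcal L-\sigma^*\sum\partial_i .$$
Every follower has $p_i\le1/K$. A sequence of times is *late* if $t_K/L\to\infty$. The functions used below, and their generators, are bounded by powers of $\sum e^{|x_i|}$, so Dynkin's formula applies to them.

### 3.1 An exact identity

Let $W$ be the limit of $\sum e^{\lambda(x_i(t)-\sigma^*t)}$ for a free BBM started from one particle at 0. Since $\lambda<1$, we have $\mathbf EW=1$ and $W>0$ almost surely [Ne, Ky].

Splitting at the first branching time $\tau$ gives $W\overset d=e^{\lambda(\sqrt2B_\tau-\sigma^*\tau)}(W'+W'')$, with independent copies $W',W''$. Hence, for continuous $f$ of at most logarithmic growth, $u(x)=\mathbf Ef(e^{\lambda x}W)$ solves the resolvent equation
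$$u''-\sigma^*u'+\mathbf Ef\big(e^{\lambda x}(W'+W'')\big)-u=0.\tag2$$

Attach independent copies $W_i$ to the particles, and write $\mathbf E$ for the expectation over them. Put
$$w_i=e^{\lambda x_i}W_i,\qquad S=\sum w_i,\qquad q_i=w_i/S.$$
Let $f(w)$ be one of $\log S$, $S^{i\theta}$, $S^{-1/20}$ or $H^\pi[q]$, and put $\hat f=\mathbf Ef(w)$. (The negative moment is finite by Lemma 3.1 below.) Each such $f$ depends only on the total weights of families. A birth at $i$ therefore replaces $W_i$ by a sum of two copies, and by (2) leaders contribute nothing to $\mathcal L_*\hat f$. A follower contributes $\partial_i^2-\lambda\partial_i=\lambda^2w_i^2\partial_{w_i}^2$. Thus
$$\mathcal L_*\hat f=\lambda^2\sum_{i\text{ follower}}\mathbf E\big[w_i^2\,\partial^2_{w_i}f\big].\tag3$$

Let $\phi(u)=\mathbf Ee^{-uW}$ and $\vartheta(p)=\Gamma(a)p^2\phi''(p)$. For $\alpha<2$ put
$$I=\int_0^\infty u^{-1-\alpha}(1-\phi(u))^2\,du.\tag4$$

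**Lemma 3.1.** *We have $\phi(u)\le Cu^{-1/5}$. As $p\to0$,*
$$\vartheta(p)\sim\alpha^2\Gamma(\alpha)Ip^\alpha\ \ (\alpha<2),\qquad 4p^2\log\tfrac1p\ \ (\alpha=2),\qquad\tfrac{2\alpha}{\alpha-2}p^2\ \ (\alpha>2).$$
*In particular $\varepsilon_K\sim(a-1)K\vartheta(1/(Z_*K))$. If $q=pW/(1+pW)$ and $g$ is bounded and continuous on $[0,1)$, then $\mathbf E[q^2g(q)]=\vartheta(p)(\Lambda(g)+o(1))$.*

*Proof.* Equation (2) gives $\lambda^2u^2\phi''-u\phi'=\phi(1-\phi)$, and $\phi(\infty)=0$. For large $u$ the right side is at least $\phi/2$. The same operator sends $u^{-1/5}$ to at most $u^{-1/5}/2$. The maximum principle gives the first claim.

The bounded function $\psi=u\phi'+1-\phi$ satisfies $u\psi'=u^2\phi''=\alpha(\psi-(1-\phi)^2)$. Hence
$$\psi(u)=\alpha u^\alpha\int_u^\infty v^{-1-\alpha}(1-\phi(v))^2\,dv.$$
Since $1-\phi(v)\sim v$ at 0, the asymptotics of $\vartheta$ follow.

Let $U(x)=\mathbf E[W^2;W\le x]$, whose Laplace–Stieltjes transform is $\phi''$. Karamata's Tauberian theorem [BGT, Theorem 1.7.1] gives $U(1/p)\sim\phi''(p)/\Gamma(3-a)$. So $U(du/p)/\phi''(p)$ converges vaguely on $[0,\infty)$ to $u^{1-a}du/\Gamma(2-a)$, or to $\delta_0$ if $a=2$. It gives $[0,u]$ mass at most $Cu$ for $u\ge1$. Now pass to the limit in
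$$\mathbf E[q^2g(q)]=p^2\int(1+u)^{-2}g\Big(\frac u{1+u}\Big)U(du/p).\qquad\square$$

**Lemma 3.2.** *The limits in (a) and (b) are uniform as $p_*\to0$.*

*(a) For any partition of the particles into sets $A$, $\mathbf E\max_A|\sum_{i\in A}p_i(W_i-1)|\to0$.*

*(b) If $|\Xi|\le1$ and $\Xi$ depends only on $(W_j)_{j\ne i}$, then $\mathbf E[q_i^2g(q_i)\Xi]=\vartheta(p_i)(\Lambda(g)\mathbf E\Xi+o(1))$.*

*(c) In every configuration, $\sum_{\rm followers}\mathbf Eq_i^2\le C\varepsilon_K$.*

*Proof.* (a) Truncate $W$ at $R$ and sum the variances over $A$. This gives the bound $R\sqrt{p_*}+2\mathbf E[W;W>R]$.

(b) Put $S_i=\sum_{j\ne i}p_jW_j$, which tends to 1 in probability by (a). Apply Lemma 3.1 conditionally, with $p=p_i/S_i$. The conditional expectation, divided by $\vartheta(p_i)$, is at most $C(1+S_i^{-2})$. For $p_*\le1/40$, Jensen's inequality gives
$$\mathbf Ee^{-uS_i}=\prod_{j\ne i}\phi(up_j)\le\phi(u/40)^{39}\le C(1+u)^{-7}.$$
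Thus $\mathbf ES_i^{-4}\le C$, which gives uniform integrability.

(c) Move every leader down to $\xi$. This increases $q_i$ for each follower and makes $p_*\le1/K$. By (b), the sum is at most $C\sup_{p\le1/K}\vartheta(p)/p\le C\varepsilon_K$. $\square$

### 3.2 Local equilibrium

Define $m$ by $\sum e^{\lambda(x_i-m)}=Z_*K$. Put
$$z_i=x_i-m,\qquad\rho=\sum p_i\delta_{z_i},\qquad J=1+\int|z|\,d\rho,\qquad\rho_*(dz)=Z_*^{-1}e^{\lambda z}u_*(z)\,dz.$$
The measure $\rho_*$ has mass 1.

**Lemma 3.3.** *At late times, $\mathbb EJ^2\le C$ and $\mathbb Ep_*\to0$.*

*Proof.* Fix $0<\eta<\min(1/2,\alpha-1)$ and let $\beta=1\pm\eta$. Put $Z_\beta=\sum e^{\beta\lambda x_i}$ and $V_\beta=K^{\beta-1}\sum p_i^\beta$. Then
$$\mathcal L_*Z_\beta=\lambda^2(\beta-1)\Big[(\beta-\alpha)\sum_{\rm leaders}e^{\beta\lambda x_i}+\beta\sum_{\rm followers}e^{\beta\lambda x_i}\Big].$$
One of the two sums has a negative coefficient. The other is at most $K^{1-\beta}Z^\beta$: use Hölder's inequality if $\beta<1$, and $p_i\le1/K$ if $\beta>1$. Therefore
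$$\mathcal L_*Z_\beta\le Z_\beta\big(-c+C\min(1,V_\beta^{-1})\big).$$
Let $\gamma=1/20$. By concavity, $A=Z_\beta^{\gamma/\beta}$ satisfies an inequality of the same form.

Let $B=\mathbf ES^{-\gamma}$. Since $\mathbf EW^{-2\gamma}<\infty$, Jensen's inequality gives $B\asymp Z^{-\gamma}$ and $\mathbf ES^{-2\gamma}\le CZ^{-2\gamma}$. By (3), Cauchy–Schwarz and Lemma 3.2(c), $\mathcal L_*B\le C\sqrt{\varepsilon_K}\,B$.

Moving a particle to the right, or duplicating it, increases $A$ and decreases $B$. Hence $\mathcal L_*(AB)\le A\mathcal L_*B+B\mathcal L_*A$. So the translation-invariant function
$$V=K^{\gamma(\beta-1)/\beta}AB\asymp V_\beta^{\gamma/\beta}$$
satisfies $\mathcal LV\le-cV+C$. Initially $V\le K^C$, so $\mathbb EV\le C$ at late times. Finally, $J\le C+C\log(V_{1-\eta}+V_{1+\eta})$ by Jensen's inequality, and $p_*^{1+\eta}\le K^{-\eta}V_{1+\eta}$. $\square$

Put $\beta_i=\lambda$ for followers and $\beta_i=\lambda-\chi$ for leaders.

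**Lemma 3.4.** *Let $d\in\{1,2\}$, and let $k\in C^2(\mathbb R^d)$ have bounded first and second derivatives. Let $e_i\in[-1,1]$ be inherited marks, and put*
$$U=\sum_{i_1,\dots,i_d}k(z_{i_1},\dots,z_{i_d})\prod_le_{i_l}p_{i_l}.$$
*Up to an error $O(p_*J)$, $\mathcal LU$ is the same sum with $k$ replaced by $\sum_l(\partial_l^2+\beta_{i_l}\partial_l)k$.*

*Proof.* Substitute $p_i=e^{\lambda z_i}/(Z_*K)$ to write $U=\Theta(z)$. We have $\partial_im=p_i$ and $\partial_i^2m=\lambda p_i(1-p_i)$. A birth at $i$ increases $m$ by $\chi\log(1+p_i)$. So every particle, leader or follower, contributes $\sigma^*p_i+O(p_i^2)$ to $\mathcal Lm$. The chain rule and Taylor's formula give
$$\mathcal LU=\mathcal L_*\Theta+O\Big(\sum p_i^2(J+|z_i|)\Big).$$
In the variable $z_i$, the operator $\mathcal L_*$ sends $e^{\lambda z}k$ to $e^{\lambda z}(k''+\beta_ik')$. The diagonal terms for $d=2$ are of the same order as the error. $\square$

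**Lemma 3.5.** *At late times, $\rho\to\rho_*$ weakly and $\xi-m\to0$, both in probability.*

*Proof.* Let $F(y)=K^{-1}\#\{z_i>y\}$ and $F_*(y)=\int_y^\infty u_*$. Put
$$R(y)=\int(1-e^{\lambda(y-z)})_+\,\rho(dz),\qquad G=-R'=\lambda Z_*^{-1}e^{\lambda y}F.$$
Define $R_*$ and $G_*$ in the same way from $\rho_*$, and let $D=R-R_*$. Then $\mathcal E=\int D^2=\sum p_ip_jk(z_i,z_j)$. Here $k(z,z')$ is the $L^2$ inner product of $(1-e^{\lambda(\cdot-z)})_+-R_*$ and the same function with $z'$. This kernel satisfies the hypotheses of Lemma 3.4.

Let $\varphi(z)=\sum_jp_jk(z,z_j)$. Then $\varphi'(z)=\int_{y<z}\lambda e^{\lambda(y-z)}D(y)\,dy$ and $\varphi''=\lambda D-\lambda\varphi'$. Using $\lambda\rho=\lambda G-G'$, we get
$$\sum p_i(\varphi''+\beta_i\varphi')(z_i)=\int D'G+\int D\,\lambda Z_*^{-1}e^{\lambda y}f(F),\qquad f(F)=\lambda F-\chi\min(F,1).$$
The right side vanishes if $(G,F)$ is replaced by $(G_*,F_*)$, because $u_*=\chi\min(F_*,1)$. Subtracting, we find that it equals
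$$-\int D'^2-\int\bar\beta DD',\qquad\bar\beta=\int_0^1f'(\theta F+(1-\theta)F_*)\,d\theta.$$
Since $f$ is convex, $\bar\beta$ is nonincreasing. So $-\int\bar\beta DD'=\frac12\int D^2\,d\bar\beta\le0$, and
$$\mathcal L\mathcal E\le-2\|D'\|_2^2+Cp_*J.$$

We have $\mathcal E\le\|D\|_1\le CJ$. Nash's inequality $\|D\|_2^3\le C\|D\|_1^2\|D'\|_2$, Hölder's inequality and Lemma 3.3 now give
$$\frac d{dt}\mathbb E\mathcal E\le-c(\mathbb E\mathcal E)^3+o(1)\quad\text{on }[t_K/2,t_K].$$
Thus $\mathbb E\mathcal E\to0$. The function $R$ is the tail of $\rho$ convolved with a reflected exponential law, whose Fourier transform has no zeros. Hence $\rho\to\rho_*$, and so $F(y)\to F_*(y)$ for every $y$. As $F_*$ is strictly decreasing and $F_*(0)=1$, we get $\xi-m\to0$. $\square$

This proves Theorem 3(a). Let $P_s$ be the semigroup of the diffusion $Y$, whose drift is $\beta(z)=\lambda-\chi\mathbf 1_{z>0}$. It is strong Feller, and it is reversible and ergodic with respect to $\rho_*$.

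**Lemma 3.6.** *Let $\varphi$ be bounded with finitely many discontinuities, and let $t$ be late.*

*(a) For fixed $s>0$ and inherited marks $e_i\in[-1,1]$ assigned at time $t-s$,*
$$\sum e_ip_i\varphi(z_i)\Big|_t-\sum e_ip_iP_s\varphi(z_i)\Big|_{t-s}\to0\quad\text{in }L^2.$$
*(b) If $t-u\to\infty$, then $\max_A|\sum_{i\in A}p_i(\varphi(z_i)-\rho_*(\varphi))|\to0$ in probability. The maximum is over families from time $u$.*

*Proof.* (a) By Lemma 3.5 we may assume $\varphi\in C_c^\infty$. Let $\beta^\eta$ be smooth, nonincreasing and equal to $\beta$ outside $[-\eta,\eta]$, and let $P^\eta$ be its semigroup. Synchronous coupling gives
$$\|(P_s^\eta\varphi)'\|_\infty\le\|\varphi'\|_\infty,\qquad\|P_s^\eta\varphi-P_s\varphi\|_\infty\le\eta\|\varphi'\|_\infty.$$
Consider $U_{t'}=\sum e_ip_iP^\eta_{t-t'}\varphi(z_i)$. By Lemma 3.4, its drift is bounded by $C\sum p_i|\beta_i-\beta^\eta(z_i)|+C_\eta p_*J$. This has mean at most $C\eta+o(1)$. Applying Lemma 3.4 to $U^2$ shows that the bracket of $U$ grows at rate at most $C_\eta p_*J$. Let $K\to\infty$ and then $\eta\to0$. The quantities are bounded, so the convergence holds in $L^2$.

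(b) Assume $\rho_*(\varphi)=0$ and give the families independent random signs. By (a),
$$\limsup\mathbb E\sum_A\Big(\sum_{i\in A}p_i\varphi(z_i)\Big)^2\le\rho_*(|P_s\varphi|)^2 .$$
Let $s\to\infty$. $\square$

### 3.3 Proofs of the theorems for $\chi>1$

Property (G1) is contained in Lemma 3.3.

Write $\nu\approx p$ if $\max_A|\nu(A)-p(A)|\to0$ in probability, where $A$ runs over the whole population and the families from times $u_1,\dots,u_m$. Give some variables of $H^\pi$ a common value $i$ and fix the others. The resulting function of $i$ is constant or is the indicator of one such family. So weights $\nu\approx p$ of bounded mass can be replaced by $p$, one variable at a time.

**Uniform sampling.** By Lemma 3.5, the uniform weights on the leaders differ by $o(1)$ in $\ell^1$ from $p_i\varphi_1(z_i)$, where $\varphi_1=Z_*e^{-\lambda z}\mathbf 1_{z>0}$. Since $\rho_*(\varphi_1)=1$, Lemma 3.6(b) proves (G3).

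Next, iterate Lemma 3.6(a), taking as marks products of functions of earlier ancestral positions. This shows that the line of a particle sampled from $p$ converges to the stationary diffusion $Y$. Reversibility and reweighting by $\varphi_1$ give Theorem 3(c).

**Averaging.** Put $\mu_i=a(a-1)\lambda^2\vartheta(p_i)/\varepsilon_K$ for followers and $\mu_i=0$ for leaders. By Lemmas 3.1 and 3.5, $\mu$ differs by $o(1)$ in $\ell^1$ from $p_i\varphi_0(z_i)$, where
$$\varphi_0=a\lambda^2Z_*e^{(a-1)\lambda z}\mathbf 1_{z<0},\qquad\rho_*(\varphi_0)=1.$$
So $\sum\mu_i\to1$ at late times, and $\mu\approx p$ when $t-u_1\to\infty$. For $\Xi_i$ as in Lemma 3.2(b),
$$\lambda^2\sum_{\rm followers}\mathbf E[q_i^2g(q_i)\Xi_i]=\frac{\varepsilon_K}{a(a-1)}\Big(\Lambda(g)\sum_i\mu_i\mathbf E\Xi_i+o(1)\Big).\tag5$$
Here $o(1)$ tends to 0 in probability at late times, and it is bounded by Lemma 3.2(c).

Let $\mathcal Df=((1-q)^2f')'$. For $a<2$, the density $\varrho$ of $\Lambda$ satisfies $\mathcal D\varrho=a(a-1)\varrho/q^2$. Two integrations by parts give
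$$\Lambda(\mathcal Df)=a(a-1)\Lambda(f/q^2).\tag6$$
This holds for polynomials divisible by $q^2$, and for $f=(1-q)^{-i\theta}-1-i\theta q/(1-q)$. For $a=2$ it is immediate.

**Genealogy.** Let $\pi$ have $b$ blocks, and put $\hat H^\pi=\mathbf EH^\pi[q]$. By Lemma 3.2(a), $\hat H^\pi=H^\pi[p]+o(1)$.

For a set $\mathcal J$ of blocks, let $H_{\mathcal J}(i)$ be the average of $H^\pi$ when the variables in $\mathcal J$ equal $i$ and the others are sampled proportionally to $(w_j)_{j\ne i}$. It does not depend on $W_i$, and
$$H^\pi[q]=\sum_{\mathcal J}f_{|\mathcal J|}(q_i)H_{\mathcal J}(i),\qquad f_k(q)=q^k(1-q)^{b-k}.$$
On functions of $q_i$, the operator $w_i^2\partial_{w_i}^2$ acts as $q_i^2\mathcal D$.

When $t-u_1\to\infty$, we have $\sum_i\mu_i\mathbf EH_{\mathcal J}(i)=H^{\pi_{\mathcal J}}[p]+o(1)$, where $\pi_{\mathcal J}$ is obtained by merging the blocks in $\mathcal J$. Note that $\pi_{\mathcal J}=\pi$ if $|\mathcal J|\le1$, and that $\sum_{\mathcal J}\mathcal Df_{|\mathcal J|}=\mathcal D1=0$. By (3), (5) and (6),
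$$\varepsilon_K^{-1}\mathcal L\hat H^\pi=\sum_{|\mathcal J|\ge2}\Lambda_{b,|\mathcal J|}\big(\hat H^{\pi_{\mathcal J}}-\hat H^\pi\big)+o(1).$$
Dynkin's formula and bounded convergence prove (G2).

**Speed.** Let $\hat f=\mathbf E\log S$. By Jensen's inequality, $|\hat f-\log Z|\le|\mathbf E\log W|$. Also $0\le\log Z-\lambda\max x_i\le\log N_t$. Section 6 shows that $\mathbb E\max x_i(t)/t\to\sigma_K$, so $\mathbb E\hat f_t/t\to\lambda\sigma_K$. By (3) and (5), uniformly for $t\ge L^2$,
$$\mathbb E\,\mathcal L\hat f=\lambda\sigma^*-\frac{\varepsilon_K(1+o(1))}{a(a-1)}.$$
This is Theorem 2(b) for $\chi>1$.

**Fluctuations.** Let $\hat f=\mathbf ES^{i\theta}=Z^{i\theta}+o(1)$. Write $S=ZS_j/(1-q_j)$ in the term of (3) belonging to the follower $j$. Then (5) and (6) give $\mathcal L_*\hat f=\varepsilon_K(\Psi(\theta)\hat f+o(1))$. By Dynkin's formula, for late $t$,
$$\mathbb E\big[e^{i\theta\lambda(m_{t+s/\varepsilon_K}-m_t-\sigma^*s/\varepsilon_K)}\,\big|\,\mathcal F_t\big]\to e^{s\Psi(\theta)}\quad\text{in }L^1.$$
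Iterating this and using $\xi-m\to0$ proves Theorem 3(b).

## 4. Pulled fronts: speed and motion

In Sections 4 and 5 we consider $0\le\chi\le1$, or the $N$-BBM. Put
$$r=(\log L)^2,\qquad M=\log\sum e^{x_i}.$$
A quantity is *negligible* if it is $O(L^{-A})$ for every $A$; an example is $e^{-cr}$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

For a width $\ell\sim L$, put
$$\omega=\varpi/\ell,\qquad v=v_\ell=2\sqrt{1-\omega^2},\qquad G(y)=\omega^{-1}\sin\omega y.$$
The solutions of $h''-vh'+h=0$ are $e^{vz/2}$ times sinusoids of frequency $\omega$. Note that $dv_\ell/d\ell\sim\varepsilon_K$. Let $c_\chi=1-\chi$ if $\chi<1$, and $c_\chi=\omega$ if $\chi=1$.

**Upper bound.** Let $h=h_\ell$ equal $e^{(v-\chi)z}$ for $z\le0$. Continue it as the $C^1$ solution of $h''-vh'+h=0$. Its first zero is $\ell'=\ell+O(1)$, and
$$h(z)=A_\ell\,e^{vz/2}G(\ell'-z)\ \text{ on }[0,\ell'],\qquad A_\ell\asymp c_\chi .$$
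On $(-\infty,\ell')$ the function $h$ is log-concave, so $\chi h'\le\chi(v-\chi)h\le h$. It increases up to $\ell'-2$. We have $ce^z/L\le h\le CLe^z$ on $[0,\ell'-2]$, and $h'(\ell'-2)\ge ce^\ell/L$.

In the frame of speed $v$, only leaders with $z<0$ contribute positively to the drift of $\sum h(z_i)$, and each contributes at most 1. Let $b_t=b_0+vt+\varrho_t$, where $\varrho$ is the smallest nondecreasing process that keeps all particles below $b_t+\ell'-2$. Put $U_t=\sum h(x_i-b_t)$. Then
$$U_t+h'(\ell'-2)\varrho_t-Kt\quad\text{is a supermartingale.}\tag7$$
Hence $\sigma_K\le v_\ell+CKLe^{-\ell}$. Taking $\ell=L+4\log L$ gives the upper bound in Theorem 2(b).

**Lower bound.** Let $5\log L\le\theta\le r$ and $\ell=L-2\theta$. Put $\tilde h=\chi e^{z/\chi}$ for $z\le0$, read as 0 if $\chi=0$. For $z>0$, solve $\tilde h''-v\tilde h'+\tilde h=0$ with $\tilde h(0)=\chi$ and $\tilde h'(0+)=1$, until the point $\ell''=\ell+O(1)$ where $\tilde h'=\tilde h/4$. Beyond $\ell''$, keep $\tilde h'=\tilde h/4$. Put
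$$g=e^\theta\tilde h/K,\qquad v'=v-2\sup_{z\le\ell''}g'=v-O(e^{-\theta}),\qquad P_b=\prod_i\frac1{1+g(x_i-b)}.$$
The function $f=1/(1+g)$ satisfies, on each of the three intervals,
$$f''-v'f'+f^2-f=-f^2\Big(g''-v'g'+g-\frac{2g'^2}{1+g}\Big)\le0.$$
For $\chi=0$, the kink at 0 has the same sign.

A follower adds $P_b\,\frac{g-\chi g'}{1+g}(x_i-b)$ to the drift of $P_b$. In the $N$-BBM, removal adds at most $KP_b\,\frac g{1+g}(\xi-b)$. In both models the total vanishes for $b>\xi$, and otherwise it is at most $P_b|\log P_b|\le\sqrt{P_b}$. Since $\tilde h(z)\ge cz$,
$$\int\big((\mathcal L+v'\partial_b)P_b\big)_+db\le\int_0^\infty(1+g(z))^{-K/2}dz\le Ce^{-\theta}.\tag8$$
So $m^-=\int(\mathbf 1_{b>0}-P_b)\,db$ has drift at least $v_\ell-Ce^{-\theta}$.

We also have
$$1-P_{M-L+u}\le e^{2\theta-u},\qquad\text{and}\qquad P_{M-L-u}\le e^{\theta-u/4}\ \text{ if }N\le KL^5.\tag9$$
The first bound follows from $\tilde h\le CLe^z$. For the second we may assume $u\ge4\theta$. Particles with $x_i-b\ge1$ then carry at least half of $\sum e^{x_i-b}=Ke^u$. For $z\ge1$ we have $\tilde h(z)\ge cL^{-1}\min(e^z,e^{(3\ell+z)/4})$, which is subadditive in $e^z$. Hence $1/P_b\ge\sum g(x_i-b)\ge cL^{-1}e^{u/4-\theta/2}$.

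By (9), $m^-\le M-L+C\theta$ in every configuration. Taking $\theta=5\log L$ and $t\to\infty$ completes the proof of Theorem 2(b).

**Lemma 4.1.** *Uniformly over initial configurations with at most $KL^5$ particles:*

*(i) $\mathbb EM_t=M_0+v_Lt+O(\log L)$ for $t=O(L^3)$;*

*(ii) w.o.p., $|M_t-M_0-v_Lt|\le r/2$ for all $t\le L^{5/2}$.*

*Proof.* For the upper bounds use (7) with $b_0=M_0-L$. Then $U_0\le CKL^5$ and $e^{M_t-b_t}\le CLU_t+N_t$. For (i), take $\ell=L+10\log L$ and use Jensen's inequality. For (ii), take $\ell=L+r$. By the maximal inequality, w.o.p. $\varrho_t\le1$ and $U_t+N_t\le Ke^{r/4}$ throughout.

For the lower bound in (i), take $\theta=5\log L$. By (9), $m^-\ge M-L-C\theta$ at time 0, and we have already bounded the drift of $m^-$.

For the lower bound in (ii), take $\theta=r/30$ and $b_0=M_0-L-8\theta$. By (8) and (9), the process $\int_{b_0-1}^{b_0}P_{b+v't}\,db$ has negligible initial value and negligible positive drift. So w.o.p. it stays below $1/2$. Then (9) gives $M_t\ge M_0+v't-10\theta-2$. $\square$

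## 5. Pulled fronts: genealogy

All times in this section are of order $L^3$. The population exceeds $KL^4$ by such a time with probability $O(e^{-K})$, and all processes are tacitly stopped if it does. When we use Lemma 4.1(ii) on a time window, we also stop if its conclusion fails.

Fix $\ell=L+20r$, with its $\omega$, $v$ and $G$. The *depth* of particle $i$ is $y_i=M-x_i$, so that $\sum e^{-y_i}=1$. If $\kappa_i>0$, then $y_i\ge L$. At most $K/e$ particles have depth less than $L-1$, so in both models
$$\sum\kappa_ie^{-y_i}\le2\sum_{y_i\ge L-1}e^{-y_i}.$$
Put
$$Z=\sum_{2r\le y_i\le\ell-2r}e^{-y_i}G(y_i)\le L.$$

### 5.1 There is little mass at the back

**Lemma 5.1.** *For $w\in\{r^2,L^{1/4}\}$ and each time $t$, w.o.p.*
$$\sum_{y_i\ge L-w}e^{-y_i}\le\frac{C(wr)^3}{c_\chi L^3}\,Z+e^{-3r/4}.\tag{10}$$

*Proof.* Let $\tau_1=L^2/r^2$ and $t_0=t-\tau_1$. For $s\in[t_0,t]$ use the coordinate $z=x-M_{t_0}-2(s-t_0)+\ell$. By Lemma 4.1(ii), $|z_i-(\ell-y_i)|\le r$. So $Ke^{19r}\le\sum e^{z_i}\le Ke^{21r}$, and $z_i\le21r$ whenever $\kappa_i>0$.

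Call a quantity *small* if it is $O(L^CKe^{18r})$. Particles with $z_i\le18r$ make only small contributions below. Let $\mathcal I=[18r,21r]$.

Let $\iota=1$ if $\chi<1$ and $\iota=0$ if $\chi=1$. Put $\psi_u(z)=z^\iota u^{-\iota-1/2}e^{-z^2/4u}$ and
$$\psi^1=\psi_{w^2+t-s},\qquad\psi^2=\psi_{\tau_1+t-s},\qquad\psi=\psi^1-3\psi^2,\qquad U_s=\sum e^{z_i}\psi(z_i).$$
The function $\psi$ solves the backward heat equation. By (1), the drift of $U$ is
$$-\sum\kappa_ie^{z_i}\big((1-\chi)\psi-\chi\psi'\big)(z_i).$$
The ratio $f=\psi^1/\psi^2$ decreases on $z>0$. At time $t_0$ it is at most $2^{3/2}<3$, so $U_{t_0}^+$ is small.

Let $k=(\log\psi^2)'$, so that $\psi'=k\psi+\psi^2f'$. We claim that $\psi'\le k_*\psi$ on $\mathcal I$ for some $k_*\in k(\mathcal I)$.

* If $\psi\ge0$ on $\mathcal I$, take $k_*=\max_{\mathcal I}k$.
* If $\psi\le0$ on $\mathcal I$, take $k_*=\min_{\mathcal I}k$.
* Otherwise, let $k_*$ be the value of $k$ at the zero of $\psi$. On $\mathcal I$ we have $3r\,\mathrm{osc}\,k\le1/2$ and $\sup|f'|\le2\inf|f'|$. Hence $(k-k_*)(f-3)\le|f'|$, as required.

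Moreover $\chi k_*\le1-\chi$, since $k\le\iota/z$. So the drift of $U$ is at most a small term plus
$$-(1-\chi-\chi k_*)\sum_{z_i\in\mathcal I}\kappa_ie^{z_i}\psi(z_i).$$

Suppose $U_s\ge0$. If $\psi(z_i)<0$ for some $z_i\in\mathcal I$ with $\kappa_i>0$, then $\psi<0$ at all leaders. In the $N$-BBM this contradicts $U_s\ge0$. In the Go-or-Grow system it implies that the sum over followers is at least $U_s\ge0$. In every case the positive part of the drift is small whenever $U_s\ge0$.

The bracket of $U$ grows at rate at most
$$C\sum(1+\kappa_i)e^{2z_i-z_i^2/10\tau_1}\le CKe^{21r}\max_{z\le L+21r}e^{z-z^2/10\tau_1}\le K^2.$$
So the martingale part is w.o.p. uniformly small. By considering the last time at which $U<0$, we conclude that $U_t^+$ is small w.o.p.

At time $t$, we have $\psi^1\ge cw^{-3}$ on $[18r,2w]$. On $[18r,L/2]$ we have $\psi^2(z_i)\le Cr^3G(y_i)/(c_\chi L^3)$. For $z\ge L/2$ we have $\psi^2\le e^{-cr^2}$. Dividing by $\sum e^{z_i}$ gives (10). $\square$

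### 5.2 The oscillating wave

**Lemma 5.2.** *The equation $\phi''-v\phi'+\phi^2-\phi=0$ has a positive solution on $\mathbb R$ with the following properties, uniformly in $K$.*

*(a) For $z\le0$, $1-\phi(z)=e^{vz/2}G(z_0-z)+O(e^{3z/2})$, where $z_0=O(1)$. This expansion may be differentiated any fixed number of times.*

*(b) On $[-\ell+r,\infty)$, $\phi$ decreases, $c\log(1+e^z)\le-\log\phi\le C(1+|z|)e^z$, and $|\phi^{(k)}|\le C_k\phi|\log\phi|$ for $k\ge1$.*

*Proof.* Take the positive branch of the stable manifold of the saddle point $(\phi,\phi')=(0,0)$. For $v=2$ it is the decreasing KPP wave. It depends continuously on $v$ on every half-line $[-R,\infty)$.

The function $g=1-\phi$ solves $g''-vg'+g=g^2$. The equilibrium $g=0$ attracts as $z\to-\infty$, with exponents of real part $v/2$. Hence $|g|+|g'|\le Ce^{4z/5}$ for $z\le0$, uniformly for $v$ near 2. Variation of constants gives
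$$e^{-vz/2}g(z)=\int_z^\infty G(y-z)\,e^{-vy/2}g(y)^2\,dy.$$
Extending the integral to $\mathbb R$ changes it by $O(e^{3z/5})$. The positive measure $e^{-vy/2}g^2dy$ has mass of order 1 and bounded first absolute moment. So the full integral equals $A\,G(z_0-z)$, with $A\asymp1$ and $z_0=O(1)$. A bounded translation makes $A=1$. Derivatives are controlled by differentiating the integral and using the equation. This proves (a).

Part (b) follows from (a) on $[-\ell+r,-R]$, for a large constant $R$. On $[-R,\infty)$ it follows from continuity in $v$ and the exponential decay at the saddle. $\square$

For a function $f$, put
$$f_k(z)=(-\partial_s)^kf(z+\log s)\big|_{s=1}=\mathcal P_k(\partial)f(z),\qquad\mathcal P_k(X)=(-1)^kX(X-1)\cdots(X-k+1).$$
The main term in (a) is $\omega^{-1}\mathrm{Im}\,e^{i\omega z_0+\mu z}$, where $\mu=v/2-i\omega$. We have $\mathcal P_1(\mu)=-1+O(\omega)$, and $\mathcal P_k(\mu)=-i\omega(k-2)!+O(\omega^2)$ for $k\ge2$. So on $[-2L,0]$,
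$$-\log\phi=e^z(G(-z)+O(1)),\qquad\phi_1=e^z(G(-z)+O(1)),\qquad\phi_k=O(e^z)\ \ (k\ge2).\tag{11}$$

Let $d=\chi\phi'+\phi-\phi^2$ for the Go-or-Grow system, and $d=1-\phi$ for the $N$-BBM. Its main term is that of (a) with an extra factor $1-\chi\mu$ inside the imaginary part. In all cases $(1-\chi\mu)e^{i\varpi}=-c_\chi(1+O(\omega))$. Hence, for $z+\ell=O(r)$,
$$d_0=c_\chi e^z(z+\ell+O(1)),\qquad d_1=O(r)\,c_\chi e^z,\qquad d_k\sim(k-2)!\,c_\chi e^z\ \ (k\ge2).\tag{12}$$

### 5.3 A second exact identity

In this subsection $H$ is any function of $n\ge1$ particles, with $|H|\le1$, that depends only on their families from a fixed earlier time. For a tuple $\mathbf i$, let $n_j$ be the number of its entries equal to $j$. Put
$$\Phi_b=\prod_j\phi(x_j-b),\qquad H_b=\sum_{\mathbf i}H(\mathbf i)\prod_j\phi_{n_j}(x_j-b),$$
$$\hat H=\frac1{(n-1)!}\int H_b\,db,\qquad m=\int(\mathbf 1_{b>0}-\Phi_b)\,db,\qquad R=v-\mathcal Lm.$$

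Give each family $A$ a parameter $s_A$. Let $\Phi_b^s$ be the product of the factors $F_j=\phi(x_j-b+\log s_A)$, for $j\in A$. Then
$$H_b=\sum H(A_1,\dots,A_n)\prod_l(-\partial_{s_{A_l}})\,\Phi_b^s\Big|_{s=1}.$$
In particular, $H\equiv1$ gives $H_b=\mathcal P_n(-\partial_b)\Phi_b$ and $\hat H=1$.

By the equation for $\phi$, free motion and branching act on $\Phi_b^s$ as $-v\partial_b$. Only the loss remains. Differentiating in $s$ gives
$$(\mathcal L+v\partial_b)H_b=\sum_i\kappa_i\sum_{\mathbf i}H(\mathbf i)\,d_{n_i}(x_i-b)\prod_{j\ne i}\phi_{n_j}(x_j-b).\tag{13}$$
The same formula holds for $\Phi_b$, with $n=0$. Its integral over $b$ is $(n-1)!\,\mathcal L\hat H$ for $n\ge1$, and $R$ for $n=0$.

In the $N$-BBM, a birth and a removal are simultaneous. This adds to (13) the derivatives of $\Phi_b^s\,(F_i^{-1}-1)\sum_j(F_j-1)$, where $i$ is the leftmost particle. That term lacks the factor $\kappa_i=K$, so the next bounds show that it is negligible.

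**Bounds in every configuration.** Write $b=M+\beta$. Let $Y_b$ be the sum of $-\log\phi(x_j-b)$ over particles with $x_j-b\ge-\ell+r$. By Lemma 5.2(a) and $N\le KL^4$, the other particles contribute negligibly. By Lemma 5.2(b) and (11),
$$Y_b\ge-c\beta\ \ (\beta\le0),\qquad ce^{-\beta}Z\le Y_b=e^{-\beta}(Z+O(r))\ \ (|\beta|\le r/2).\tag{14}$$

Lemma 5.2(b) bounds both $H_b$ and (13) by $Ce^{-Y_b/2}$. For the $N$-BBM we use here that the leftmost particle contributes at most $Y_b/K$ to $Y_b$. For $\beta\ge0$, these two quantities and $1-\Phi_b$ are also $O(Le^{-\beta/2})$.

So the range $|\beta|>r/2$ contributes negligibly to $\hat H$, $\mathcal L\hat H$ and $R$. In the remaining range, the terms of (13) with $y_i>L+3r$ are negligible, and (12) applies to the others. It follows that
$$|\hat H|+|\mathcal L\hat H|+|R|\le Cr,\qquad|m-M|\le C\log L,\qquad R^-\text{ is negligible}.\tag{15}$$
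When (10) holds with $w=r^2$, which is the case w.o.p., (12) and (14) improve this to
$$\sup_b|(\mathcal L+v\partial_b)\Phi_b|+|\mathcal L\hat H|+|R|\le r^CL^{-3}.\tag{16}$$

**Lemma 5.3.** *Each of the following holds with probability at least $1-L^{-c}$.*

*(a) For given $t_0\in[t-L^{5/2},t]$, $\ e^{M_t-M_{t_0}-v(t-t_0)}(Z_t+r)\ge cL^{-1/16}(Z_{t_0}+1)$.*

*(b) $Z_t\ge L^{1/10}$.*

*Proof.* (a) Take $b=M_{t_0}+\log(L^{-1/16}(Z_{t_0}+1))$. By (14), $\Phi_b\le L^{-c}$ at time $t_0$. By (15) and (16), $\mathbb E\Phi_{b+v(t-t_0)}\le L^{-c}$ at time $t$, with a smaller $c$. When this product is at most $1/2$, (14) gives the claim.

(b) Let $w=L^{1/4}$, $t_0=t-w^2$ and $z=x-M_{t_0}-2(s-t_0)$. Let $\psi(s,z)$ be the probability that $z+\sqrt2B$ stays below $r$ for a time $t-s$. It decreases in $z$. By (1), $\sum e^{z_i}\psi(s,z_i)$ is a supermartingale until a particle reaches $r$, and w.o.p. none does. Its initial value is at most
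$$\sum e^{-y_i}\min\Big(1,\frac{y_i+r}w\Big)\le\frac{C(Z_{t_0}+r)}w\quad\text{w.o.p.}$$
Here we used $G(y)\ge c\min(y,w)$ for $y\le L-w$, and (10) for larger depths. By Markov's inequality, $e^{M_t-M_{t_0}-2w^2}\le L^{1/16}(Z_{t_0}+r)/w$ with probability at least $1-L^{-c}$. Together with (a), this gives $Z_t+r\ge cL^{1/8}/r$. $\square$

Call a configuration *good* if $Z\ge L^{1/10}$ and (10) holds with $w=r^2$. At each time this has probability at least $1-L^{-c}$. In a good configuration put
$$p_i=Z^{-1}e^{-y_i}G(y_i)\mathbf 1_{2r\le y_i\le\ell-2r},\qquad\zeta=\frac{c_\chi}Z\sum\kappa_ie^{-y_i}\le r^CL^{-3}.$$
Otherwise put $p=0$. Then $\max p_i$ is negligible, so (G1) holds. By (10), the $p$-mass at depths greater than $L-r^2$ is $o(1)$.

**Expansion in a good configuration.** Put $\varsigma=e^{-\beta}Z$. By (14), values $\varsigma>r$ contribute negligibly. For the other values with $|\beta|\le r/2$, (11) and (14) give
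$$\Phi_b=e^{-\varsigma}+O(L^{-c}),\qquad\sum_j\Big|\frac{\phi_1}\phi(x_j-b)-\varsigma p_j\Big|=O(L^{-c}),\qquad\sum_j|\phi_k(x_j-b)|=O(L^{-c})\ \ (k\ge2).$$
Hence $H_b=e^{-\varsigma}\varsigma^nH[p]+O(L^{-c})$. The inner sums in (13) expand in the same way.

For $\mathcal J\subset\{1,\dots,n\}$, let $H_{\mathcal J}(i)$ be the average of $H$ when the variables in $\mathcal J$ equal $i$ and the others are sampled from $p$. Integrating over $\beta$, we obtain
$$\hat H=H[p]+O(L^{-c}),\qquad\mathcal L\hat H=\sum_{\mathcal J}\sum_i\nu_i^{(|\mathcal J|)}H_{\mathcal J}(i)+O(L^{-3-c}),\tag{17}$$
where
$$\nu_i^{(k)}=\frac{\kappa_i\mathbf 1_{y_i\le L+3r}}{(n-1)!}\int_{-r/2}^{r/2}d_k(-y_i-\beta)\,e^{-\varsigma}\varsigma^{n-k}\,d\beta.$$
By (12), $|\nu_i^{(k)}|\le\kappa_ie^{-y_i}$ and $\sum_i|\nu_i^{(k)}|\le r^CL^{-3}$. Moreover,
$$\sum_i\nu_i^{(k)}=(1+o(1))\,\zeta\,\frac{(k-2)!\,(n-k)!}{(n-1)!}+O(L^{-3-c})\ \ (k\ge2),\qquad\sum_{\mathcal J}\sum_i\nu_i^{(|\mathcal J|)}=O(L^{-3-c}).\tag{18}$$
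The second relation is (17) for $H\equiv1$. The fraction in the first is the Bolthausen–Sznitman rate $\Lambda_{n,k}$.

The same computation with $n=0$ gives
$$R=\frac{c_\chi}Z\sum_{y_i\le L+3r}\kappa_ie^{-y_i}\big(\ell-y_i-\log Z+O(1)\big)+O(L^{-3-c}).$$
Depths greater than $L+20\log L$ contribute $O(L^{-10})$. Since $r\gg\log L$,
$$R=(1+o(1))\,20r\,\zeta+O(L^{-3-c}).\tag{19}$$

### 5.4 The losses are neutral

Let $\tau=r^2L^2$ and $t_0=\lfloor t\rfloor-\tau$. From now on, families are from time $t_0$.

Let $\ell_2=L+r^{3/2}$, and let $h=h_{\ell_2}$ be the function from Section 4, with first zero $\ell_2'$. Use the coordinate
$$z=x-M_{t_0}-v_{\ell_2}(s-t_0)+\ell_2-r.$$
The speeds $v_L$, $v_\ell$ and $v_{\ell_2}$ differ by $o(1/\tau)$. Let $\mathbb E'$ be expectation restricted to the event of Lemma 4.1(ii) for the window starting at $t_0$. On that event the coordinate of $M$ stays in $[\ell_2-2r,\ell_2-r/4]$.

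Call a position *high* if $z\ge\ell_2-r^2$. Define two sets of ordered pairs of distinct particles.

* $B_t$ consists of pairs from different families whose ancestral lines have not met during $[t_0,t]$.
* $B_t'$ consists of pairs from the same family whose lines separated at a position that is not high.

**Lemma 5.4.** *(a) $\mathbb E\max_Ap(A)\le L^{-c}$.*

*(b) Both*
$$\mathbb E'\sum_{B_t\cup B_t'}e^{-y_i-y_j}\qquad\text{and}\qquad\mathbb E'\int_{\lfloor t\rfloor}^{\lfloor t\rfloor+1}\sum_{B_s}\kappa_ie^{-y_i-y_j}\,ds$$
*are at most $e^{-r^{3/2}/2}$.*

*(c) The $p$-mass of particles whose line has been high during $[t_0,t]$ tends to 0 in probability.*

*Proof.* (a) Let $H(i,j)$ be the indicator that $i$ and $j$ are in the same family. By (15)–(17), $\mathbb E\hat H$ is $O(L^{-c})$ at time $t_0$ and changes by at most $r^C/L$ up to time $t$. By (17) again, $\mathbb E\sum_Ap(A)^2\le L^{-c}$.

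(b) Mark a particle once its line has visited $z\le0$. Consider
$$\sum_{\rm marked}h(z_i)+\#\{\text{unmarked particles}\}.$$
This starts below $N_{t_0}$ and has drift at most $2K$. It does not jump at a marking, because $h(0)=1$. Its mean therefore stays below $CKL^4$. It follows that
$$\mathbb E'\sum_{\rm marked}e^{-y_i}\le L^Ce^{2r-r^{3/2}}.$$

For unmarked pairs we use log-concavity, as in the two-point argument of [AC]. Let $\eta(u)=\sin(\frac\pi4+\frac{\pi u}{4\ell_2})$, and let
$$V=\sum h(z_i)h(z_j)\eta(z_i-z_j),$$
summed over unmarked pairs in $B_s$ with $z_i>z_j$. Markings and meetings only decrease $V$. Free motion and branching contribute, for each pair,
$$h(z_i)h(z_j)\Big[2\eta''+2\Big(\frac{h'}h(z_i)-\frac{h'}h(z_j)\Big)\eta'\Big]\le-\frac c{L^2}\,h(z_i)h(z_j)\,\eta.$$
The loss terms are nonpositive. Indeed $h\ge\chi h'$, and if $i$ is a follower then so is $j$, so the drift $\chi$ never increases $z_i-z_j$. Hence $\mathbb E'V\le L^Ce^{2\ell_2-cr^2}$ from time $\lfloor t\rfloor$ on.

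Next consider the sum of $h(z_i)h(z_j)$ over unmarked pairs in $B_s'$. It starts at 0. Its drift is at most $2\sum_{\text{not high}}h(z_i)^2\le L^Ce^{2\ell_2-r^2}$.

Since $e^{-y_i}\le CLe^{2r-\ell_2}h(z_i)$ for unmarked $i$, these three estimates prove the first bound. When $\kappa_i\le1$, the second follows from it. In the $N$-BBM, the drifts of the first two functionals contain the loss terms
$$-\sum_{\rm marked}\kappa_ih(z_i)\qquad\text{and}\qquad-\sum(\kappa_i+\kappa_j)h(z_i)h(z_j)\eta .$$
Both functionals are nonnegative. So the expected time integrals of these terms over $[\lfloor t\rfloor,\lfloor t\rfloor+1]$ obey the same estimates.

(c) Let $\varrho$ be a smooth cutoff, equal to 1 on $[0,1/8]$ and to 0 beyond $1/4$. With the parameters $v,\omega$ of $\ell_2$, put
$$f(z)=3r^2A_{\ell_2}e^{vz/2}\cos(\omega(\ell_2'-z))\,\varrho\big((\ell_2'-z)/L\big).$$
Then $f\ge h$ at high positions, $f$ vanishes where $\kappa_i>0$, and $f''-vf'+f\le Cr^2L^{-3}h$.

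Sum $h$ over the particles whose line has been high, and $f$ over the others. This sum starts below $CA_{\ell_2}r^2e^{\ell_2-r}$. Its drift is at most $K+Cr^2L^{-3}\sum h(z_i)$. As in (7), the mean of $\sum h(z_i)$ stays below $CA_{\ell_2}Le^{\ell_2-r}$. So our sum has mean at most $CA_{\ell_2}r^4e^{\ell_2-r}$ at time $t$.

Let $P$ be the mass in (c). Since $h(z_i)\ge cA_{\ell_2}e^{z_i}G(y_i)$ when $p_i>0$, we get
$$\mathbb E'\big[e^{M_t-M_{t_0}-v(t-t_0)}Z_tP\big]\le Cr^4.$$
By Lemma 5.3, the factor in front of $P$ exceeds $cL^{1/10-1/16}$ with probability tending to 1. $\square$

Call signed weights $\nu$ *unlabelled* if $\sum|\nu_i|\le1$ and $\nu_i$ is a function of $x_i(t)$ and of the path of the point measure up to time $t$.

**Lemma 5.5 (switching).** *Let $|H|\le1$ be an $\mathcal F_{t_0}$-measurable function of the families. For unlabelled weights $\nu,\nu',\nu^1,\dots,\nu^k$,*
$$\Big|\mathbb E\sum_{i,j,\mathbf i}\nu_i\nu_j'\prod_l\nu^l_{i_l}\,\big(H(i,\mathbf i)-H(j,\mathbf i)\big)\Big|\le2\,\mathbb E\sum_{B_t}|\nu_i\nu_j'|+4\sum_l\mathbb E\max_A|\nu^l|(A).$$

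*Proof.* Terms with $i$ and $j$ in the same family vanish. The right side bounds the terms with $(i,j)\in B_t$, and those in which some $i_l$ belongs to the family of $i$ or of $j$.

Group the remaining terms by the Ulam–Harris labels $(u,u')$ of the ancestors of $i$ and $j$ at the first meeting of their lines after $t_0$. For fixed labels, this meeting occurs at a stopping time, at which $u$ and $u'$ have the same position. The dynamics do not depend on labels. By the strong Markov property, exchanging the futures of $u$ and $u'$ preserves the law of the process.

The exchange preserves the path of the point measure, hence all weights. It preserves the families of the $i_l$, and it exchanges the families of $i$ and $j$. So the expected contributions of $(u,u')$ and $(u',u)$ cancel. $\square$

### 5.5 Proof of (G2)

Let $\Theta_t=(20r)^{-1}\int_{u_1}^tR_s^+\,ds$. By $\mathcal Lm=v-R$, (15) and Lemma 4.1(i),
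$$\mathbb E[\Theta_t-\Theta_s\mid\mathcal F_s]=\frac{(v_\ell-v_L)(t-s)+O(\log L)}{20r}=\varepsilon_K(t-s)+o(1),$$
uniformly for $u_1\le s\le t\le u_0$. Therefore
$$\mathbb E\Theta_{u_0}^2=2\,\mathbb E\int_{u_1}^{u_0}\mathbb E[\Theta_{u_0}-\Theta_s\mid\mathcal F_s]\,d\Theta_s=s_1^2+o(1).$$
So $\Theta_{u_0}\to s_1$ in $L^2$.

Return to the functions $H^\pi$ of Section 2. Put $\hat{\mathbf H}=(\hat H^\pi)_\pi$ and $E_t=\exp(-\min(\Theta_t,s_1+1)\mathbf Q)$. The matrix $E_t$ is bounded and depends only on the path of the point measure. We claim that
$$\mathbb E\int_{u_1}^{u_0}E_t\,\mathcal L\hat{\mathbf H}_t\,dt=\mathbb E\int_{u_1}^{u_0}E_t\,\mathbf Q\hat{\mathbf H}_t\,d\Theta_t+o(1).\tag{20}$$

By (15) and (16), configurations that are not good contribute $O(r^CL^{-c})$ to either side. The first $\tau+1$ units of time contribute $O(r^C/L)$.

At the remaining times use (17). Apply Lemma 5.5 with $\nu$ equal to $L^3r^{-C}\nu^{(|\mathcal J|)}$ times an entry of $E_t$, and with all other weights equal to $p$. By Lemma 5.4(a) and (b), we may replace $H^\pi_{\mathcal J}(i)$ by
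$$\sum_jp_jH^\pi_{\mathcal J}(j)=H^{\pi_{\mathcal J}}[p],$$
where $\pi_{\mathcal J}$ merges the blocks in $\mathcal J$. The total cost is $O(r^CL^{-c})$.

By (18), this replacement turns $\mathcal L\hat{\mathbf H}$ into $\zeta(\mathbf Q\hat{\mathbf H}+o(1))+O(L^{-3-c})$. Now (19) and the boundedness of $\mathbb E\Theta_{u_0}$ give (20).

Apply Dynkin's formula to $E_t\hat{\mathbf H}_t$. By (20) and $\mathbb E(\Theta_{u_0}-s_1-1)_+\to0$,
$$\mathbb E[E_{u_0}\hat{\mathbf H}_{u_0}]=\mathbb E\hat{\mathbf H}_{u_1}+o(1).$$
By (15) and (17), we may replace $\hat{\mathbf H}$ by $\mathbf H[p]$ at both times. Since $E_{u_0}\to e^{-s_1\mathbf Q}$ in probability, (G2) follows.

### 5.6 Proof of (G3)

Let $t=u_0$. Let $\nu_i=1/K$ for leaders with $L-r\le y_i\le L+20r$, and $\nu_i=0$ otherwise. Then $\nu_i\le e^{20r}e^{-y_i}$.

**Step 1: $\sum\nu_i\to1$ in probability.** At most $Ke^{-r}$ particles have depth less than $L-r$. It remains to show that few leaders are too deep.

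Let $t_1=t-L^2$, and measure depth $\bar y$ from the line $M_{t_1}+2(s-t_1)$. Let $\psi$ solve the backward heat equation on $[3r/2,w]$ with Dirichlet conditions. Take as terminal value a fixed smooth bump on $[w-2,w-1]$, and extend $\psi$ by zero.

As long as $\xi$ is deeper than $w$, the process $\sum e^{-\bar y_i}\psi(s,\bar y_i)$ is a submartingale. By Lemma 4.1(ii), its bracket grows at rate $O(e^{-r})$. So its martingale part is $O(Le^{-r/2})$ in probability. We use this twice.

* Take $w=L-r$ on $[t_1,t-4r]$. Here $\xi$ is deeper than $w$ automatically. A good configuration at time $t_1$ has $e^{-\bar y}$-mass at least $1/L$ in $[2r,L-r^2]$, where $\psi\ge L^{-C}$. So at time $t-4r$ the mass in $[L-r-2,L-r-1]$ is at least $L^{-C}$.
* Take $w=L+r$ on $[t-4r,t]$, and suppose that $\xi$ stays deeper than $w$. Crossing a distance $2r$ in time $4r$ costs a factor $e^{-r/4}r^{-C}$. So at time $t$ the mass in $[w-2,w-1]$ is at least $L^{-C}e^{-r/4}$. This requires more than $K$ particles ahead of $\xi_t$, a contradiction.

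So, with probability tending to 1, there is a stopping time $s\in[t-4r,t]$ at which $\xi$ has depth $\bar y\le L+r$. The leaders at time $s$ have at least $K$ descendants at time $t$. By (1) with $f=e^{-x}$, the expected number of these below $\xi_s-10r$ is at most $Ke^{-2r}$. Since $\xi_s-10r\ge M_t-L-20r$, Step 1 follows.

**Step 2: $\sum_A\nu(A)^2\to0$ in probability.** Give a triple $(i,i',j)$ the weight $\nu_i\nu_{i'}p_j$, and consider the triples with $i$ and $i'$ in the same family. By Lemma 5.4 and (10), we may discard triples of total weight $o(1)$ and assume that:

* $i\ne i'$, and their lines separated at a high position;
* $j$ is in another family, and its line has not been high;
* $y_j<L-r$, so that $x_j>x_i$.

The lines of $i$ and $j$ must then meet after the lines of $i$ and $i'$ separate. Let $(u,u',u'')$ be the labels of the three ancestors at the first such meeting. Exchange the futures of $u$ and $u''$, as in Lemma 5.5.

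This preserves the law and the weights. It produces a triple in which $j$ and $i'$ are in the same family, and the new triple determines $(u,u',u'')$. So the remaining triples have expected weight at most
$$\mathbb E\sum_A\nu(A)p(A)\le\mathbb E\max_Ap(A)\to0.$$

**Step 3.** By Steps 1 and 2 and Lemma 5.4, Lemma 5.5 lets us replace $\nu$ by $p$ in $\mathbb EH[\nu]$, one variable at a time. This proves (G3) and completes the proof of Theorem 1.

## 6. Fixed $K$: proof of Theorem 2(a)

This section uses nothing from Sections 3–5. We allow fewer than $K$ particles, all of which are then leaders.

Let $X_1\ge\dots\ge X_N$ be the ranked positions, with $X_k=-\infty$ for $k>N$. Let $g_k=X_k-X_{k+1}$ for $k<N$, and $g_k=\infty$ for $k\ge N$. Attach to each rank $k$ a Brownian motion, and to each rank $k\le K$ a Poisson clock that duplicates it.

Between births, the ranked particles are competing Brownian particles. We use Sarantsev's pathwise comparison theorems [Sa, Section 3]. For two such systems with the same drivers, one possibly with extra particles at the left end, the coordinatewise order on positions is preserved. So is the coordinatewise order on gaps. Duplicating rank $k$ inserts a zero gap at index $k$, and this also preserves both orders. Hence the Go-or-Grow system is monotone in positions and in gaps.

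**Speed.** By (1), $\mathbb Ee^{X_1(t)}\le Ce^{Ct}$. Also $X_1$ dominates a Brownian motion. So $X_1(t)/t$ is bounded in $L^2$ for $t\ge1$.

Let $D_{s,t}$ be the value of $X_1(t)$ for the system started at time $s$ from one particle at 0. Monotonicity gives $D_{0,t}\ge D_{0,s}+D_{s,t}$. By Kingman's subadditive ergodic theorem, $D_{0,n}/n$ converges almost surely to a constant $\sigma_K$.

Any finite configuration dominates a single particle. With positive probability, it is dominated by the one-particle system at time 1, and this event is independent of the later drivers. Hence $X_1(n)/n\to\sigma_K$ from every initial configuration.

By Borel–Cantelli, almost surely the following hold for all large $n$:

* On $[n,n+1]$ there are at most $\log n$ births.
* On $[n,n+1]$ the Brownian motion of each particle oscillates by at most $\log n$.
* The clock of rank 1 rings at least $K$ times in $[n-\sqrt n,n]$.

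Follow one line of descent from each of the $K$ particles created by these rings. For $t\in[n,n+1]$, these lines and $X_1(t)$ are within $O(\sqrt n\log^2n)$ of $X_1(n)$. Thus $\xi_t/t$ and $X_1(t)/t$ converge to $\sigma_K$ almost surely, and the latter also converges in $L^1$.

**Convergence in law.** Let $\mathsf P_t$ be the semigroup of the gaps, viewed in the compact space $[0,\infty]^{\mathbb N}$. The one-particle state $\top=(\infty,\infty,\dots)$ is maximal. So for continuous increasing $f$, $\mathsf P_tf(\top)$ decreases in $t$. Its limit is $\pi(f)$ for some probability measure $\pi$, under which all gaps are finite.

Let $g$ be a finite configuration with positive gaps. Started from $\top$, the gaps at time 1 are at most $g$ with some probability $\delta>0$. Therefore
$$\mathsf P_{t+1}f(\top)\le(1-\delta)\mathsf P_tf(\top)+\delta\,\mathsf P_tf(g)\le\mathsf P_tf(\top).$$
So $\mathsf P_tf(g)\to\pi(f)$. All gaps are almost surely positive at time 1, so this holds from every initial configuration.

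It remains to check that $\pi$ is carried by locally finite configurations. Let $b_n\to\infty$ be the mean of the maximum of $n$ independent $\mathcal N(0,2)$ variables. The conditional mean of $X_1(t+1)-X_1(t)$ is always nonnegative. It is at least $b_n-R$ when $X_1-X_n<R$. Since $\mathbb EX_1(t)\le C(1+t)$,
$$\pi(X_1-X_n<R)\le\frac C{b_n-R}\to0\quad(n\to\infty).$$
So the gaps have infinite sum $\pi$-almost surely. At such a sequence, the point measure seen from $X_K$ is a continuous function of the gaps, for the vague topology. This proves Theorem 2(a). $\square$
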